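\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ceil}[1]{\lceil #1 \rceil}
\newcommand{\floor}[1]{\lfloor #1 \rfloor}
\newcommand{\Pairs}{\mathcal{P}}
\newcommand{\Sq}{\mathcal{S}}
\newcommand{\Graph}{\mathcal{G}}

\begin{document}

\title{Tight Lower Bounds for Exact Hopsets in Sparse Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An \emph{exact hopset} is a set of weighted edges whose addition to a graph preserves all distances and lets each distance be attained by a path with few edges. Every graph with $n$ vertices and $m$ edges has one with size $O(n)$ and hopbound $O(\sqrt n)$, and Bodwin and Hoppenworth (2023) proved that this is optimal up to logarithmic factors. An algorithm that reads its input, however, can afford $O(m)$ new edges, and against that budget the best known lower bound is $\tilde\Omega(n^{1/3})$. Do sparse graphs have better hopsets than dense ones?

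We prove that they do not. For every $c\ge 2$ there is a weighted $n$-vertex graph with \emph{maximum degree 3} in which every exact hopset with $cn$ edges has hopbound at least
\[
\sqrt{n/c}\,\big/\,2^{O(\sqrt{\log c})}.
\]
Thus the optimal hopbound for size $O(m)$ is $\Theta(\sqrt n)$, and the whole tradeoff between size and hopbound is the same in bounded-degree graphs as in general graphs, up to $n^{o(1)}$ factors. The same construction raises the lower bound for $O(m)$-size exact hopsets of \emph{unweighted} graphs from $\Omega(n^{2/7})$ to $\Omega(n^{1/3})$, and the diameter lower bound for $O(m)$-size \emph{shortcut sets} from $\Omega(n^{2/9})$ to $\Omega(n^{1/4})$. Both previous bounds are due to Hoppenworth, Xu, and Xu (2025).

Our main tool is a graph with $N$ inputs, $N$ outputs, and only $N^{1+o(1)}$ edges, in which the distance from input $a$ to output $a'$ is exactly $(a-a')^2$. Its construction resembles the recursion with correlated copies that Abboud, Bodwin, and Pettie introduced for spanner lower bounds.
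\end{abstract}

\section{Introduction}

\emph{Hopsets}~\cite{UY91,KS97,Cohen00} and \emph{shortcut sets}~\cite{Thorup92} are two ways of adding edges to a graph $G=(V,E)$ so that a search from any vertex finishes in few rounds. Throughout, $n=|V|$ and $m=|E|$.

\begin{description}
\item[Exact Hopsets.] Let $G$ be directed or undirected, with nonnegative weights. An \emph{exact hopset} is a set $H$ of new edges $(u,v)$, each with weight $\dist_G(u,v)<\infty$. Its \emph{hopbound} is the least $\beta$ such that every pair $s,t$ at finite distance is joined in $G\cup H$ by a path with length $\dist_G(s,t)$ and at most $\beta$ edges.

\item[Shortcut Sets.] Let $G$ be directed. A \emph{shortcut set} is a subset $H$ of the transitive closure of $G$. Its \emph{diameter} is the least $\beta$ such that whenever $s$ can reach $t$, it can do so with at most $\beta$ edges of $G\cup H$. Equivalently, $H$ is an exact hopset with hopbound $\beta$ when every edge of $G$ is given weight zero.
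\end{description}

These objects underlie the work-efficient parallel algorithms for reachability and shortest paths~\cite{Fineman18,JLS19,RHMGZ23,CF23,ABGS26}, in which $\beta$ governs the depth and $m+|H|$ governs the work. The natural budget for $H$ is therefore $O(m)$, or $m^{1+o(1)}$. In this paper we determine the best hopbound that an exact hopset can guarantee on this budget. We begin by reviewing what is known for size $O(n)$, and why size $O(m)$ has been harder to understand.

\subsection{Hopsets with $O(n)$ Edges}

A folklore construction, going back to Ullman and Yannakakis~\cite{UY91}, samples $\sqrt p$ vertices and joins every two of them. This gives an exact hopset with size $p$ and hopbound $\tilde O(n/\sqrt p)$. The greedy method of Berman, Raskhodnikova, and Ruan~\cite{BRR10} achieves $O(n/\sqrt p)$.\footnote{Let $h(u,v)$ be the fewest edges on a shortest $u$--$v$ path in $G\cup H$, and suppose the largest finite value of $h$ lies in $(D/2,D]$, where $D$ exceeds a suitable constant. The finite values sum to at most $n^2D$. A new edge across the middle third of a path attaining the maximum lowers $\Omega(D^2)$ values by $\Omega(D)$ each. Hence $O(n^2/D^2)$ edges suffice to halve $D$, and these costs form a geometric series.}
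Kogan and Parter~\cite{KP22a} showed that shortcut sets can do better: size $\tilde O(n)$ suffices for diameter $\tilde O(n^{1/3})$. Bernstein and Wein~\cite{BW23} extended their bound to $(1+\epsilon)$-approximate directed hopsets.

No such improvement is possible for exact hopsets. Bodwin and Hoppenworth~\cite{BH23} proved that size $O(n)$ forces hopbound $\tilde\Omega(\sqrt n)$ in weighted graphs, and diameter $\tilde\Omega(n^{1/4})$ for shortcut sets. Vassilevska Williams, Xu, and Xu~\cite{VXX24} simplified and derandomized the second construction and removed its logarithmic factors.

\subsection{Hopsets with $O(m)$ Edges}

The lower bounds above exhibit a set of \emph{critical pairs} and show that a new edge cannot be of much help to many pairs at once. In these graphs the number of critical pairs is $O(m)$, so a hopset with size $O(m)$ can simply join each pair by an edge.

The standard remedy is the \emph{alternation product}, which interleaves two graphs so that each edge lies on many critical paths. Hesse~\cite{Hesse03} used it to prove that $O(m)$-size shortcut sets can require diameter $\Omega(n^{1/17})$, refuting a conjecture of Thorup~\cite{Thorup92}. The exponent was raised to $1/11$ by Huang and Pettie~\cite{HP21}, to $1/8$ by Lu et al.~\cite{LVWX22}, to $1/5$ by Vassilevska Williams et al.~\cite{VXX24}, and to $2/9$ by Hoppenworth, Xu, and Xu~\cite{HXX25}. The last paper also gives $\Omega(n^{2/7})$ for exact hopsets of unweighted graphs. For weighted graphs, Haeupler, Roeyskoe, and Zhang~\cite{HRZ26} record $\tilde\Omega(n^{1/3})$ as the best bound, implicit in the combination of~\cite{BH23} with an alternation product.

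The product adds a dimension to the underlying grid, and that dimension costs a polynomial factor in $n$. Haeupler et al.~\cite{HRZ26} reached the exponents $1/4$ for shortcut sets and $1/3$ for unweighted exact hopsets, but only for \emph{certified} sets, in which every new edge is the concatenation of two edges of $G\cup H$. They regarded $\Omega(n^{1/4})$ for unrestricted shortcut sets as beyond the available techniques.

\begin{figure}[t]
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|l|c|c|c|}
\hline
 & \textbf{Exact hopsets,} & \textbf{Exact hopsets,} & \textbf{Shortcut}\\[-1ex]
\textbf{Citation} & \textbf{weighted} & \textbf{unweighted} & \textbf{sets}\\\hline
Hesse~\cite{Hesse03} & & & $\Omega(n^{1/17})$\\
Huang \& Pettie~\cite{HP21} & & & $\Omega(n^{1/11})$\\
Lu et al.~\cite{LVWX22} & & & $\Omega(n^{1/8})$\\
Implicit in~\cite{BH23}; see~\cite{HRZ26} & $\tilde\Omega(n^{1/3})$ & & \\
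Vassilevska Williams, Xu \& Xu~\cite{VXX24} & & & $\Omega(n^{1/5})$\\
Hoppenworth, Xu \& Xu~\cite{HXX25} & & $\Omega(n^{2/7})$ & $\Omega(n^{2/9})$\\\hline
\textbf{New lower bounds} & $\Omega(n^{1/2})$ & $\Omega(n^{1/3})$ & $\Omega(n^{1/4})$\\\hline\hline
Upper bounds of~\cite{UY91,BRR10,KP22a} & $O(n^{1/2})$ & $O(n^{1/2})$ & $\tilde O(n^{1/3})$\\\hline
\end{tabular}
\caption{\label{fig:table}The hopbound or diameter attainable with $O(m)$ new edges. The new lower bounds hold in graphs with maximum degree 3. They lose only a polylogarithmic factor for size $\tilde O(m)$, and an $n^{o(1)}$ factor for size $m^{1+o(1)}$.}
\end{figure}

\subsection{New Results}

\paragraph{Exact Hopsets.}
Our main result, Theorem~\ref{thm:weighted}, is that some weighted graphs with maximum degree 3 require hopbound $\sqrt{n/c}/2^{O(\sqrt{\log c})}$ of every exact hopset with $cn$ edges. The graphs can be taken to be undirected or acyclic, and their weights are polynomially bounded integers. This has the following consequences.
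\begin{itemize}
\item The worst-case hopbound of $O(m)$-size exact hopsets is $\Theta(\sqrt n)$.
\item For every $p\in[n,n^2]$, the worst-case hopbound of size-$p$ exact hopsets in bounded-degree graphs is $n^{1-o(1)}/\sqrt p$. Sparsity of the input improves the exponent at no point of the tradeoff.
\item An algorithm that adds an exact hopset with size $m^{1+o(1)}$ and then runs Bellman--Ford needs $n^{1/2-o(1)}$ rounds in the worst case, however the hopset is found.
\end{itemize}

\paragraph{Unweighted Graphs and Shortcut Sets.}
With $cn$ new edges and maximum degree 3, we prove a hopbound lower bound of $n^{1/3}/c$ for unweighted undirected graphs (Theorem~\ref{thm:unweighted}) and a diameter lower bound of $n^{1/4}/c^{3/4}$ for shortcut sets (Theorem~\ref{thm:shortcut}), again up to a factor $2^{O(\sqrt{\log c})}$. These improve on~\cite{HXX25} and remove the certification hypothesis from the $\tilde O(m)$-size bounds of~\cite{HRZ26}; see Figure~\ref{fig:table}. The shortcut bound for size $O(m)$ now equals the best one known for size $O(n)$. Unlike our main result, these two bounds are not known to be tight.

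\paragraph{Sparse Graphs for Squared Distances.}
We use no alternation product. In graphs of the Bodwin--Hoppenworth type, consecutive layers are joined by dense bipartite graphs whose weights are a quadratic function of the displacement. We show that these bipartite graphs can be replaced by much sparser graphs with the same distances. By Theorem~\ref{thm:squaring}, the $N\times N$ matrix $(a-a')^2$ is the input/output distance matrix of a DAG with $N2^{O(\sqrt{\log N})}$ edges. The replacement keeps every critical pair and adds no dimension.

The construction resembles one in the spanner lower bounds of Abboud, Bodwin, and Pettie~\cite{ABP18}. They build a graph with input and output ports by substituting a copy of the previous level for each interior vertex of a layered graph. Convexity then \emph{correlates} the copies: a critical path must use the same pair of ports in every copy that it meets. They use this correlation to accumulate additive error. We use a similar correlation to carry information. If two consecutive copies are forced to make the same displacement, then the graph does not need extra vertices to remember that displacement between them.

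\subsection{Related Work}

The outer geometry of Section~\ref{sect:graph} and the counting argument of Lemma~\ref{lem:counting} are adapted from Bodwin and Hoppenworth~\cite{BH23}, in the deterministic style of~\cite{VXX24,HXX25}. Recording weights in an extra coordinate, and making a DAG undirected by adding a large constant per layer, are familiar devices; see, e.g.,~\cite{HXX25}. Our recursion also owes something to Carstensen's lower bound for parametric shortest paths~\cite{Carstensen83,MS01}, where consecutive copies of a small graph are made to follow the same path. Its division by residue classes resembles the fast Fourier transform~\cite{CT65}.

For two hops, near-quadratic size lower bounds in sparse graphs were known. Kosowski, Uzna\'nski, and Zuzic~\cite{KUZ19} proved that hub labelings of degree-3 graphs can require total size $n^2/2^{O(\sqrt{\log n})}$, using squared distances in a high-dimensional grid; see also~\cite{KKR26}. Approximate hopsets of undirected graphs behave very differently from exact ones~\cite{Cohen00,EN16,ABP18}. Hopsets and shortcut sets that may add Steiner \emph{vertices} are studied in~\cite{Reviving25,Steiner26}. Our lower bounds do not apply to them.

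\subsection{Organization}

Section~\ref{sect:squaring} constructs the sparse graph for squared distances. Section~\ref{sect:graph} assembles copies of it into one hard graph, from which all our bounds are derived. Section~\ref{sect:hopsets} treats weighted and unweighted exact hopsets, and Section~\ref{sect:shortcuts} treats shortcut sets. Section~\ref{sect:conclusion} lists open problems.

\section{The Squaring Graph}\label{sect:squaring}

We write $[N]=\{0,\ldots,N-1\}$, and logarithms are to base 2. A directed graph is \emph{layered} if its vertices are partitioned into a sequence of layers and every edge leads from one layer to the next. In this section the vertices of the first layer are \emph{input ports}, those of the last are \emph{output ports}, and $\dist(a,a')$ is the distance from input $a$ to output $a'$. We allow negative weights until Section~\ref{sect:normalize}.

\subsection{A Recursive Construction}

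Fix an integer $B\ge 2$. We define layered graphs $\Sq_0,\Sq_1,\ldots$, where the input ports and the output ports of $\Sq_k$ are each numbered $0,\ldots,B^k$.

\paragraph{The Base Case.}
$\Sq_0$ has an edge of weight $(a-a')^2$ from input $a$ to output $a'$, for all $a,a'\in\{0,1\}$.

\paragraph{The Inductive Case.}
We first explain the plan. Split the two port numbers into high and low parts, $a=BA+\alpha$ and $a'=BA'+\alpha'$, so that
\[
(a-a')^2=B^2(A-A')^2+2B(A-A')(\alpha-\alpha')+(\alpha-\alpha')^2 .
\]
Recursion handles the first term and a small biclique handles the last. The middle term is the obstacle, since a sparse graph has only enough vertices to remember one high part and one low part at a time. We therefore move the high part twice. A path goes from $A$ to some $X$ while remembering $\alpha$, exchanges $\alpha$ for $\alpha'$, and then goes from $X$ to $A'$. The first move can be charged a multiple of $\alpha(A-X)$, and the second a multiple of $\alpha'(X-A')$. If the two displacements are equal, then both are $(A-A')/2$, and these charges produce the middle term. Convexity makes them equal up to rounding. The rounding error will depend only on $\alpha$ and $\alpha'$, so it can be refunded at the exchange.

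Formally, let $k\ge1$. Every $a\in\{0,\ldots,B^k\}$ has a unique representation
\[
a=BA+\alpha,\qquad\text{with $\alpha\in[2B]$ and $A$ \emph{even}},
\]
and it satisfies $0\le A\le B^{k-1}$. Let $\rho(y)$ be the distance from the integer $y$ to the nearest multiple of $2B$. For each $\alpha\in[2B]$, the graph $\Sq_k$ contains a \emph{left copy} and a \emph{right copy} of $\Sq_{k-1}$, with all weights multiplied by $2B^2$. It also has its own ports, and three kinds of new edges.
\begin{itemize}
\item Input port $a=BA+\alpha$ has an edge to input $A$ of left copy $\alpha$, with weight $2\alpha^2+4B\alpha A$.
\item For all $\alpha,\alpha'\in[2B]$ and $0\le X\le B^{k-1}$, output $X$ of left copy $\alpha$ has an edge to input $X$ of right copy $\alpha'$, with weight $-4B(\alpha+\alpha')X-\rho(\alpha+\alpha')^2$.
\item Output port $a'=BA'+\alpha'$ has an edge from output $A'$ of right copy $\alpha'$, with weight $2\alpha'^2+4B\alpha'A'$.
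\end{itemize}
Since $\Sq_{k-1}$ is layered, so is $\Sq_k$.

\begin{lemma}\label{lem:square}
In $\Sq_k$ we have $\dist(a,a')=(a-a')^2$ for all $a,a'\in\{0,\ldots,B^k\}$.
\end{lemma}

\begin{proof}
We use induction on $k$; the case $k=0$ is the definition. A path from $a=BA+\alpha$ to $a'=BA'+\alpha'$ crosses left copy $\alpha$ from $A$ to some $X$, and then right copy $\alpha'$ from $X$ to $A'$. By the inductive hypothesis, the least weight of such a path for a given $X$ is
\begin{align*}
&\big[2\alpha^2+4B\alpha A\big]+2B^2(A-X)^2-\big[4B(\alpha+\alpha')X+\rho(\alpha+\alpha')^2\big]\\
&\hspace{5cm}+2B^2(A'-X)^2+\big[2\alpha'^2+4B\alpha'A'\big]\\
&\quad=2(a-BX)^2+2(a'-BX)^2-\rho(\alpha+\alpha')^2\\
&\quad=(a-a')^2+(a+a'-2BX)^2-\rho(a+a')^2 .
\end{align*}
The last line uses the identity $2u^2+2v^2=(u-v)^2+(u+v)^2$, and the congruence $a+a'\equiv\alpha+\alpha'\pmod{2B}$, which holds because $A$ and $A'$ are even. As $X$ ranges over $0,\ldots,B^{k-1}$, the number $2BX$ ranges over all multiples of $2B$ from $0$ to $2B^k$. Since $0\le a+a'\le 2B^k$, the minimum of $|a+a'-2BX|$ is exactly $\rho(a+a')$.
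\end{proof}

\begin{lemma}\label{lem:square-size}
$\Sq_k$ has at most $6\cdot 4^kB^{k+1}$ edges.
\end{lemma}

\begin{proof}
Let $m_k$ be the number of edges. Then $m_0=4$, and for $k\ge1$,
\[
m_k=4Bm_{k-1}+4B^2(B^{k-1}+1)+2(B^k+1)\le 4Bm_{k-1}+10B^{k+1}.
\]
Hence $m_k\le 4(4B)^k+\frac{10}{3}4^kB^{k+1}\le 6\cdot4^kB^{k+1}$, as $B\ge2$.
\end{proof}

\subsection{Normalizing the Weights}\label{sect:normalize}

\begin{theorem}\label{thm:squaring} {\bf (Squaring Graphs)}
Let $N\ge2$, $\lambda\ge1$, and $\mu$ be integers with $|\mu|\le\lambda$. There is a layered graph with input ports $[N]$, output ports $[N]$, at most $96N2^{4\sqrt{\log N}}$ edges, no isolated vertices, and integer weights in $[0,2\lambda N^2]$, in which
\[
\dist(a,a')=\lambda(a'-a)^2+\mu(a'-a)\qquad\text{for all $a,a'\in[N]$.}
\]
\end{theorem}

\begin{proof}
Take $k=\ceil{\sqrt{\log N}}$ and $B=\ceil{N^{1/k}}$, so that $B^k\ge N$ and $2\le B\le 2N^{1/k}$. By Lemma~\ref{lem:square-size}, $\Sq_k$ has at most $12\cdot8^kN^{1+1/k}\le 96N2^{4\sqrt{\log N}}$ edges. Delete its ports outside $[N]$, and then delete every vertex that no remaining input can reach.

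Multiply all weights by $\lambda$. Subtract $\mu a$ from the edge leaving each input $a$, and add $\mu a'$ to the edge entering each output $a'$. By Lemma~\ref{lem:square} we now have $\dist(a,a')=f(a'-a)$, where $f(j)=\lambda j^2+\mu j$. Since $|\mu|\le\lambda$, we have $f(j)\ge f(0)=0$ for every integer $j$.

Next we apply the usual reweighting by potentials. Let $\phi(v)$ be the least distance from an input to $v$, and replace each weight $w(u,v)$ by $w(u,v)+\phi(u)-\phi(v)\ge0$. The function $\phi$ vanishes on the inputs, which have no incoming edges. It also vanishes on the outputs, since $\min_af(a'-a)=0$. Thus distances between ports are unchanged.

Finally, lower every weight above $2\lambda N^2$ to that value. No distance increases, and a path that uses a lowered edge still has weight at least $2\lambda N^2\ge f(a'-a)$. So distances between ports are again unchanged.
\end{proof}

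\begin{remark}
Shortest paths inside a squaring graph need not be unique. The arguments below keep track only of the ports that a path visits.
\end{remark}

\section{The Lower Bound Construction}\label{sect:graph}

Our graph $\Graph=\Graph[x,L]$ has two parameters. The integer $x\ge2$ controls the ratio of critical pairs to edges. The parameter $L\ge1$, a power of two, controls the hopbound. Put
\[
Q=xL\qquad\text{and}\qquad R=8Lx^2 .
\]

\subsection{The Graph}

For $i\in[L]$, let $\sigma_i\in[L]$ be obtained by reversing the $(\log L)$-bit binary representation of $i$. Define
\[
f_i(j)=Lj^2+(L-2\sigma_i)j .
\]
This function is nonnegative on the integers, and
\begin{equation}\label{eqn:increment}
f_i(j)-f_i(j-1)=2(Lj-\sigma_i).
\end{equation}

The \emph{ports} of $\Graph$ are the vertices $(i,y)$ with $0\le i\le L$ and $y\in[2Q]$. \emph{Stage} $i\in[L]$ connects the ports $(i,\cdot)$ to the ports $(i+1,\cdot)$. For each $r\in[2L-1]$ it contains a copy of the graph of Theorem~\ref{thm:squaring}, with $N=2x$, $\lambda=L$, and $\mu=L-2\sigma_i$. Input $a$ of this copy is identified with $(i,rx+a)$, and output $a'$ with $(i+1,rx+a')$. The copies are otherwise disjoint.

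So far we have a layered graph with $xL^22^{O(\sqrt{\log x})}$ edges. Its maximum degree $\Delta$ is $x^{O(1)}$, since each vertex lies in at most four copies. To reduce the degree, let $\tau=\ceil{\log\Delta}+1$. At each vertex $v$ that has outgoing edges, root an out-tree with one leaf for each such edge. The root has one child, every other node has at most two, and all leaves have depth $\tau$. Attach in-trees symmetrically. Now move each old edge $(u,v)$ so that it joins its leaf in the out-tree of $u$ to its leaf in the in-tree of $v$. Tree edges have weight zero.

The result is $\Graph$. It is layered, it has maximum degree 3, its weights are integers in $[0,R]$, and no two ports are adjacent. Paths between old vertices correspond to the old paths and have the same weights. The number of edges has grown by a factor of at most $2\tau+1=O(\log x)$. Hence there is an absolute constant $C>0$ such that
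\begin{equation}\label{eqn:size}
|V(\Graph)|+|E(\Graph)|\le g\,xL^2,\qquad\text{where } g=g(x)=2^{C\sqrt{\log x}} .
\end{equation}

\begin{observation}\label{obs:stage}
Every path from $(i,y)$ to $(i+1,y')$ has weight at least $f_i(y'-y)$. If $0\le y'-y\le x$, then some path has exactly this weight.
\end{observation}

\begin{proof}
Such a path crosses a single squaring graph of stage $i$. If $0\le y'-y\le x$, then both ports belong to the copy with $r=\min\{\floor{y/x},2L-2\}$.
\end{proof}

\subsection{The Critical Pairs}

For each \emph{start} $s\in[Q]$ and \emph{direction} $q\in[Q]$, the pair $\big((0,s),(L,s+q)\big)$ is \emph{critical}. There are $x^2L^2$ critical pairs, which by (\ref{eqn:size}) is at least $x/g$ times the size of $\Graph$. Define
\[
j_i(q)=\left\lfloor\frac{q+\sigma_i}{L}\right\rfloor\in\{0,\ldots,x\}.
\]
The \emph{route} of the pair is the sequence $(i,y_i)_{0\le i\le L}$, where $y_i=s+\sum_{h<i}j_h(q)$.

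Since $\sigma$ is a permutation of $[L]$, the numbers $Lj-\sigma_i$, for $i\in[L]$ and $j\ge1$, list each positive integer once. Those with $j\le j_i(q)$ are exactly $1,\ldots,q$. Counting them, and summing them with (\ref{eqn:increment}), gives
\begin{equation}\label{eqn:totals}
\sum_{i\in[L]}j_i(q)=q
\qquad\text{and}\qquad
d_q:=\sum_{i\in[L]}f_i(j_i(q))=q(q+1)<Q^2 .
\end{equation}
In particular the route consists of ports of $\Graph$, and it ends at $(L,s+q)$.

\begin{lemma}\label{lem:route}
Let $s,q\in[Q]$ and $\theta=2q+1$.
\begin{enumerate}
\item For each $i\in[L]$, the only integer that minimizes $f_i(j)-\theta j$ is $j=j_i(q)$.
\item The distance from $(0,s)$ to $(L,s+q)$ in $\Graph$ is $d_q$. Every shortest path visits exactly the ports on the route, and has weight $f_i(j_i(q))$ in stage $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part 1. By (\ref{eqn:increment}), passing from $j-1$ to $j$ changes the function by $2(Lj-\sigma_i-q)-1$. This is negative when $j\le j_i(q)$, and positive otherwise.

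Part 2. Any path between the two ports visits one port $(i,y_i')$ for each $i$. Its displacements $j_i'=y_{i+1}'-y_i'$ sum to $q$. By Observation~\ref{obs:stage}, Part 1, and (\ref{eqn:totals}), its weight is at least
\[
\sum_if_i(j_i')=\theta q+\sum_i\big(f_i(j_i')-\theta j_i'\big)\ge\theta q+\sum_i\big(f_i(j_i(q))-\theta j_i(q)\big)=d_q .
\]
Equality holds exactly when each stage $i$ has displacement $j_i(q)$ and weight $f_i(j_i(q))$. Observation~\ref{obs:stage} provides such a path.
\end{proof}

Routes overlap, but the bit-reversal order ensures that a long segment is shared by few of them.

\begin{lemma}\label{lem:overlap}
For $1\le\ell\le L$, any sequence of $\ell+1$ ports occurs consecutively in the routes of at most $4L/\ell$ critical pairs.
\end{lemma}

\begin{proof}
The sequence determines $j_i(q)$ for $\ell$ consecutive stages $i$. Let $t\ge0$ be the largest integer with $2^{t+1}-1\le\ell$, so that $2^t>\ell/4$. These stages include an interval $I$ of $2^t$ indices that begins at a multiple of $2^t$. On $I$ the low $t$ bits of $i$ take all values and the other bits are fixed. Therefore $\{\sigma_i: i\in I\}$ is the intersection of $[L]$ with a residue class modulo $h=L/2^t$.

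Suppose $q'\ge q+h$. The integers $q+1,\ldots,q+h$ cover all residues modulo $h$, so one of them, say $u$, satisfies $u+\sigma_i\equiv0\pmod L$ for some $i\in I$. Then $j_i(q)<(u+\sigma_i)/L\le j_i(q')$, so $q$ and $q'$ cannot both be consistent with the sequence. Thus at most $h<4L/\ell$ directions are consistent with it. A direction and one port of the route determine the start.
\end{proof}

\subsection{Walking Backward}

To obtain undirected graphs we must limit what a path can gain by using edges against their orientation. For the unweighted bound it is important that the gain per edge is at most $R$, rather than the length of a whole path.

\begin{lemma}\label{lem:backward}
Consider a walk from $(0,s)$ to $(L,s+q)$, where $s,q\in[Q]$, that may traverse edges of $\Graph$ in either direction. If it takes $b$ backward steps, then the total weight $W^+$ of its forward steps satisfies $W^+\ge d_q-bR$.
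\end{lemma}

\begin{proof}
We construct a function $\psi$ on $V(\Graph)$ with $\psi(L,s+q)-\psi(0,s)=d_q$ and
\begin{equation}\label{eqn:potential}
-R\le\psi(v)-\psi(u)\le w(u,v)\qquad\text{for every edge $(u,v)$.}
\end{equation}
Summing the changes in $\psi$ along the walk then gives $d_q\le W^++bR$. It suffices to define $\psi$ before the degree reduction, since each tree vertex can inherit the value of its root.

Let $\theta=2q+1<2xL$ and $\delta_i=f_i(j_i(q))-\theta j_i(q)$. By Lemma~\ref{lem:route}(1) we have $\delta_i\le f_i(j)-\theta j$ for all integers $j$. In particular $\delta_i\le0$. Also $\delta_i\ge-\theta x$, because $f_i\ge0$. On ports, define
\[
\psi(i,y)=\theta y+\sum_{h<i}\delta_h .
\]
Then $\psi(L,s+q)-\psi(0,s)=d_q$ by (\ref{eqn:totals}), and for all $y,y'$,
\begin{equation}\label{eqn:port-potential}
\psi(i+1,y')\le\psi(i,y)+f_i(y'-y).
\end{equation}

Now fix one squaring graph in stage $i$, and let $T$ be the largest value of $\psi$ on its inputs. For each of its vertices $v$, define
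\[
\hat\psi(v)=\min\Big\{T,\ \min_{\text{inputs }a}\big(\psi(a)+\dist(a,v)\big)\Big\},
\]
where distances are measured within this copy. Since weights are nonnegative, $\hat\psi(v)\le\hat\psi(u)+w(u,v)$ on every edge of the copy. On inputs, $\hat\psi=\psi$. On outputs, $\hat\psi\ge\psi$, by (\ref{eqn:port-potential}) and because $\psi(i+1,y)\le\psi(i,y)\le T$. Set $\psi=\hat\psi$ on the remaining vertices. Outputs have no outgoing edges within the copy, so the upper bound in (\ref{eqn:potential}) holds on all its edges.

Finally, $\psi$ lies in $[T-2\theta x,\,T]$ on the inputs and interior vertices of the copy, and in $[T-3\theta x,\,T]$ on its outputs. Since $3\theta x<R$, the lower bound in (\ref{eqn:potential}) holds as well.
\end{proof}

\section{Lower Bounds for Exact Hopsets}\label{sect:hopsets}

\subsection{Counting Hops}

We first isolate the properties that the lower bound needs, so that one argument covers all versions of $\Graph$.

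\begin{definition}\label{def:instance}
An \emph{$L$-instance} consists of a graph $K$, a set of pairwise nonadjacent vertices called ports, and a set $\Pairs$ of ordered pairs of ports at finite distance. The graph is either a DAG with nonnegative weights or an undirected graph with positive weights. We require the following.
\begin{enumerate}
\item For each pair in $\Pairs$, all shortest paths visit the same sequence of $L+1$ ports, called its route.
\item For $1\le\ell\le L$, any sequence of $\ell+1$ ports occurs consecutively in the routes of at most $4L/\ell$ pairs.
\end{enumerate}
\end{definition}

By Lemmas~\ref{lem:route} and~\ref{lem:overlap}, $\Graph$ with its critical pairs is an $L$-instance.

\begin{lemma}\label{lem:counting}
In an $L$-instance with $\Pairs\neq\emptyset$, every exact hopset $H$ with $|H|\le|\Pairs|/16$ has hopbound $\beta>L/2$.
\end{lemma}

\begin{proof}
Regard an undirected edge as two directed edges, so that $H$ has at most $2|H|$ directed edges. For each of them, say $e=(u,v)$, fix a shortest $u$--$v$ path in $K$ and call it the \emph{expansion} of $e$. An edge of $K$ is its own expansion. Let $\ell(e)+1$ be the number of ports on the expansion of $e$. Edges of $K$ have $\ell(e)\le0$, because ports are nonadjacent.

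For each pair in $\Pairs$, choose a shortest path $U$ in $K\cup H$ with at most $\beta$ edges. The expansions of its edges concatenate to a shortest walk in $K$. This walk is a path, since $K$ has no cycle of weight zero. It visits $L+1$ ports, so $\sum_{e\in U}(\ell(e)+1)\ge L+1$, and therefore
\[
\sum_{e\in U:\ \ell(e)\ge1}\ell(e)\ \ge\ L+1-\beta .
\]
If $e\in U$ and $\ell(e)\ge1$, then $e$ comes from $H$, and the ports on its expansion occur consecutively in the route of the pair. Hence $e$ is used by at most $4L/\ell(e)$ pairs. Summing over all pairs gives
\[
|\Pairs|\,(L+1-\beta)\le 2|H|\cdot4L\le|\Pairs|\,L/2 . \qedhere
\]
\end{proof}

The next lemma chooses the parameters. Recall the function $g=g(x)$ from (\ref{eqn:size}).

\begin{lemma}\label{lem:parameters}
Fix constants $\Lambda,\eta\ge1$ and $\gamma\in[1,4]$. Suppose that for every $x\ge2$ and every power of two $L\ge1$ there is an $L$-instance with maximum degree 3, at most $\nu(L)=\Lambda gx^\eta L^\gamma$ vertices, and at least $\frac{x}{2g}\nu(L)$ pairs. Then for all $n\ge2$ and $c\ge2$ there is an $n$-vertex graph with maximum degree at most 3 in which every exact hopset with at most $cn$ edges has hopbound at least
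\[
(n/c^\eta)^{1/\gamma}\big/\,2^{O(\sqrt{\log c})} .
\]
This graph is one of the given instances, or a single edge, together with isolated vertices.
\end{lemma}

\begin{proof}
Let $x$ be the least integer with $\sqrt{\log x}\ge\sqrt{\log c}+C+3$. Then $x=c\,2^{O(\sqrt{\log c})}$ and $g=2^{O(\sqrt{\log c})}$. Moreover
\[
\log(x/g)=\sqrt{\log x}\,\big(\sqrt{\log x}-C\big)\ge\big(\sqrt{\log c}+3\big)^2\ge\log c+9,
\]
so $x/g\ge512c$. Let $L^*=(n/(\Lambda gx^\eta))^{1/\gamma}$ be the real solution of $\nu(L^*)=n$. It suffices to force hopbound at least $L^*/4$.

If $L^*<1$, a single edge does this. Otherwise let $L$ be the power of two in $(L^*/2,L^*]$. Then $n/16\le\nu(L)\le n$, so the instance can be padded to $n$ vertices, and it has at least $256c\cdot n/16=16cn$ pairs. By Lemma~\ref{lem:counting} the hopbound exceeds $L/2>L^*/4$.
\end{proof}

\subsection{Weighted Graphs}

Let $D$ be the number of edges on a directed path from the first layer of $\Graph$ to the last. A walk between these layers that takes $b$ backward steps has exactly $D+2b$ steps in all.

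\begin{theorem}\label{thm:weighted} {\bf (Exact Hopset Lower Bounds)}
For all $n\ge2$ and $c\ge2$ there is an undirected $n$-vertex graph, with maximum degree at most 3 and positive integer weights $O(n^2)$, in which every exact hopset with at most $cn$ edges has hopbound at least
\[
\sqrt{n/c}\,\big/\,2^{O(\sqrt{\log c})} .
\]
The same holds for a DAG.
\end{theorem}

\begin{proof}
Add $R$ to every weight of $\Graph$ and forget the orientations. By Lemma~\ref{lem:backward}, a path from $(0,s)$ to $(L,s+q)$ with $b$ backward steps has length at least
\[
R(D+2b)+d_q-bR=RD+d_q+bR .
\]
A shortest path of $\Graph$ now has length $RD+d_q$. So the shortest paths of each critical pair take no backward steps, and they are the same as in $\Graph$. This is also true if the orientations are kept.

In both cases we have an $L$-instance with at most $gxL^2$ vertices and with $x^2L^2$ pairs. Apply Lemma~\ref{lem:parameters} with $\Lambda=\eta=1$ and $\gamma=2$. The weights are at most $2R=16Lx^2$, which is $O(n^2)$ because $xL^2\le n$.
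\end{proof}

These graphs have $m\le3n/2$, so a budget of $O(m)$ edges corresponds to a constant $c$. The bound is then $\Omega(\sqrt n)$, which matches the upper bound. For a general budget $p\le n^2$, taking $c=\max\{2,p/n\}$ gives hopbound $n^{1-o(1)}/\sqrt p$ whenever $p\ge n$.

\subsection{Unweighted Graphs}

Subdividing the edges of $\Graph$ would increase its size by a factor of up to $R$ and create no new critical pairs. We instead record the accumulated weight modulo $R$ in the vertex, and let edge lengths count only the carries. This multiplies the number of pairs by $R$ as well.

\begin{theorem}\label{thm:unweighted} {\bf (Unweighted Exact Hopset Lower Bounds)}
For all $n\ge2$ and $c\ge2$ there is an undirected, unweighted $n$-vertex graph with maximum degree at most 3 in which every exact hopset with at most $cn$ edges has hopbound at least
\[
n^{1/3}\big/\big(c\,2^{O(\sqrt{\log c})}\big).
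\]
\end{theorem}

\begin{proof}
Define an undirected graph $K$ on $V(\Graph)\times[R]$. For each edge $(u,v)$ of $\Graph$ with weight $w$, and each $z\in[R]$, join $(u,z)$ to $(v,(z+w)\bmod R)$. The \emph{carry} of this edge is $\kappa=\floor{(z+w)/R}\in\{0,1\}$, and its length is $2+\kappa$. Each vertex $(v,z)$ has the same degree as $v$. It is a port if $v$ is a port. For $s,q\in[Q]$ and $z\in[R]$, put in $\Pairs$ the pair with endpoints
\[
\big((0,s),\,z\big)\qquad\text{and}\qquad\big((L,s+q),\,(z+d_q)\bmod R\big).
\]

Fix such a pair, let $\kappa_0=\floor{(z+d_q)/R}$, and consider a path between its endpoints. The path projects to a walk in $\Graph$ with, say, $b$ backward steps. Let $W^+$ and $W^-$ be the total weights in $\Graph$ of the forward and backward steps, and let $\kappa^+$ and $\kappa^-$ be their total carries. Following the second coordinate along the path gives
\[
z+(W^+-R\kappa^+)-(W^--R\kappa^-)=z+d_q-R\kappa_0,
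\]
that is,
\[
\kappa^+-\kappa^-=\kappa_0+\frac{W^+-W^--d_q}{R}.
\]
We have $W^-\le bR$, and $W^+\ge d_q-bR$ by Lemma~\ref{lem:backward}. Hence $\kappa^+\ge\kappa_0-2b$, and the path has length
\[
2(D+2b)+\kappa^++\kappa^-\ \ge\ 2D+\kappa_0+2b .
\]
When $b=0$ its length is exactly $2D+\kappa_0+(W^+-d_q)/R$. Every directed path of weight $d_q$ from $(0,s)$ to $(L,s+q)$ lifts to a path between the endpoints of our pair. It follows that these lifts are precisely the shortest paths of the pair.

By Lemma~\ref{lem:route}, the underlying paths all visit the same ports and have the same weight in each stage, so their lifts visit the same ports of $K$. This proves the first condition of Definition~\ref{def:instance}. The second follows from Lemma~\ref{lem:overlap}, because $s$, $q$, and one port of the lifted route determine $z$.

Finally, replace each edge of $K$ by a path of two or three unit edges, according to its length. By (\ref{eqn:size}) we obtain an unweighted $L$-instance with at most $2R\cdot gxL^2=16gx^3L^3$ vertices. It has $RQ^2=8x^4L^3$ pairs. Apply Lemma~\ref{lem:parameters} with $\Lambda=16$ and $\eta=\gamma=3$.
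\end{proof}

\section{Lower Bounds for Shortcut Sets}\label{sect:shortcuts}

For reachability there are no edge lengths to count the carries, so the vertex must record the entire accumulated weight.

\begin{theorem}\label{thm:shortcut} {\bf (Shortcut Set Lower Bounds)}
For all $n\ge2$ and $c\ge2$ there is an $n$-vertex DAG with maximum degree at most 3 in which every shortcut set with at most $cn$ edges has diameter at least
\[
n^{1/4}\big/\big(c^{3/4}\,2^{O(\sqrt{\log c})}\big).
\]
\end{theorem}

\begin{proof}
Define a DAG $K$ on $V(\Graph)\times[2Q^2]$. For each edge $(u,v)$ of $\Graph$ with weight $w$, include the edge from $(u,z)$ to $(v,z+w)$ whenever both vertices exist. The maximum degree is at most 3. Give every edge of $K$ weight zero, so that its exact hopsets are its shortcut sets. As before, $(v,z)$ is a port if $v$ is a port. For $s,q\in[Q]$ and $z\in[Q^2]$, put in $\Pairs$ the pair with endpoints
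\[
\big((0,s),\,z\big)\qquad\text{and}\qquad\big((L,s+q),\,z+d_q\big).
\]

Every path between these endpoints projects to a path of weight $d_q$ from $(0,s)$ to $(L,s+q)$, which is a shortest path of $\Graph$. Conversely, every such shortest path lifts to $K$. Indeed, the weights of $\Graph$ are nonnegative and $d_q<Q^2$, so the second coordinate stays in $[2Q^2]$. By Lemma~\ref{lem:route}, all these lifts visit the same $L+1$ ports. The second condition of Definition~\ref{def:instance} again follows from Lemma~\ref{lem:overlap}, since $s$, $q$, and one port of the route determine $z$.

Thus $K$ is an $L$-instance with at most $2Q^2\cdot gxL^2=2gx^3L^4$ vertices and with $Q^4=x^4L^4$ pairs. Apply Lemma~\ref{lem:parameters} with $\Lambda=2$, $\eta=3$, and $\gamma=4$.
\end{proof}

\section{Conclusion}\label{sect:conclusion}

We have shown that the classical tradeoff $\beta=O(n/\sqrt p)$ for exact hopsets with $p\ge n$ edges is already optimal in graphs with maximum degree 3. It is optimal up to a constant factor when $p=O(n)$, and up to a factor $2^{O(\sqrt{\log n})}$ in general.

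Apart from a logarithmic factor for degree reduction, the remaining loss comes from the size of the squaring graph. Can the matrix $(a-a')^2$ be realized with $N\log^{O(1)}N$ edges? A layered graph of that size would make Theorem~\ref{thm:weighted} tight up to polylogarithmic factors for every $p$.

The right exponents for shortcut sets and for unweighted exact hopsets remain open. For shortcut sets, any polynomial improvement on our $\Omega(n^{1/4})$ bound would also improve the best lower bound for size $O(n)$. Much less is known when Steiner vertices are allowed~\cite{Reviving25,Steiner26}. Theorem~\ref{thm:squaring} itself shows how much they can save on a quadratic distance matrix, which suggests that strong lower bounds in that model will need a different geometry.

\end{document}
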